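\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\pc}{p^{\mathrm{conj}}}
\begin{document}

\title{Borel summation of the small time expansion of the heat kernel. The Riemannian case\thanks{\textbf{Keywords:} heat kernel, Borel summation, Poisson formula, Selberg trace formula, conjugate points; \textbf{A.M.S. subject classification:} 58J35, 58J50, 40G10, 53C22.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
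\maketitle

\begin{abstract}
Let $M$ be a closed real analytic Riemannian manifold which either has nonpositive curvature, or has no conjugate points and a hyperbolic fundamental group. We prove that the heat kernel of its universal cover is the Borel sum, in the sense of Nevanlinna, of its small time expansion. On $M$ we prove an exact Poisson formula: the heat trace is the sum of the Borel sums of the expansions attached to the free homotopy classes of loops. For analytic surfaces, Borel summability is equivalent to the absence of conjugate points.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected real analytic Riemannian manifold of dimension $\nu\geq2$. Let $H=\nabla^*\nabla+V$, where $\nabla$ is an analytic unitary connection on an analytic Hermitian bundle over $M$ and $V$ is an analytic Hermitian potential. Examples are the Laplacians on functions and on forms. Let $X$ be the universal cover of $M$, let $d$ be its distance, and let $p_t(x,y)$ be the heat kernel of the lift of $H$ to $X$. We write
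\begin{equation}\label{conj}
p_t(x,y)=(4\pi t)^{-\nu/2}e^{-d(x,y)^2/4t}\,\pc_t(x,y).
\end{equation}
Outside the cut locus one has the Minakshisundaram--Pleijel expansion
\begin{equation}\label{MP}
\pc_t(x,y)\sim a_0(x,y)+a_1(x,y)t+a_2(x,y)t^2+\cdots\qquad(t\to0^+).
\end{equation}
Its coefficients are computed along the geodesic from $y$ to $x$, and the series usually diverges. Our first aim is to show that the heat kernel is nevertheless its Borel sum.

Our second aim concerns the eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of $H$ on $M$. When the curvature is negative, the result reads
\begin{equation}\label{selberg}
\sum_{n\geq1}e^{-\lambda_nt}=(4\pi t)^{-\nu/2}u_1(t)+(4\pi t)^{-1/2}\sum_{\gamma}e^{-L_\gamma^2/4t}u_\gamma(t)\qquad(\re t>0).
\end{equation}
Here $\gamma$ runs over the oriented closed geodesics, iterates included, and $L_\gamma$ is the length of $\gamma$. The function $u_1$ is the Borel sum of the series of heat invariants, and $u_\gamma$ is the Borel sum of a series computed along $\gamma$. There is no remainder. Thus (\ref{selberg}) extends Selberg's trace formula for the heat kernel to variable curvature.

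We work under either of the following assumptions.
\begin{itemize}
\item[(H1)] The sectional curvature of $M$ is nonpositive.
\item[(H2)] $M$ has no conjugate points and $\pi_1(M)$ is Gromov hyperbolic.
\end{itemize}
Assumption (H1) allows flats and degenerate closed geodesics. Assumption (H2) allows regions of positive curvature, and holds when the geodesic flow is Anosov [Kl, Ru]. We shall see that conjugate points always destroy Borel summability.

The idea of rebuilding a spectrum exactly from classical paths is due to Balian and Bloch [B-B]; see also Cartier and Voros [C-V]. Colin de Verdi\`ere [Co] proved an asymptotic Poisson formula for the heat trace of a generic smooth metric. It was followed by the wave trace formula [D-G] and, in negative or nonpositive curvature, by the expansions of Donnelly [Do] and Sunada [Su]. None of these expansions is resummed. Harg\'e [Ha] proved Borel summability on flat $\R^\nu$ and an exact Poisson formula on the flat torus, for a class of entire potentials, and pointed out the gap between his formula and that of [Co]. In curved spaces, the summation results known to us rely on an explicit kernel, as for hyperbolic space [Du, L-L-T]. For a general analytic metric, the Borel transform of (\ref{MP}) is known to converge near the origin. This goes back to Hadamard; see [B-G-K] and the recent work of Li, Li and Tang [L-L-T].

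The Borel transform is a fractional integral of the wave kernel, taken at the time $s$ given by $s^2=d(x,y)^2+4\tau$, where $\tau$ is the Borel variable. The propagation of analytic singularities [Sj] shows that the wave kernel is analytic in $s$ away from the lengths of geodesics. Eskin, Ralston and Trubowitz [E-R-T] used analyticity in $s$ to study periodic potentials. Borel summability asks for much more: the radius of analyticity must be at least $c/s$ as $s\to\infty$. Estimates which follow the geodesic flow, such as those of [Be], lose a factor $e^{Cs}$ and cannot give this.

Our main estimate, Proposition \ref{radius}, avoids this loss. It bounds the radius of analyticity at time $s$ from below by the least \emph{bending energy} of a broken geodesic of length about $s$ with the given boundary condition. To prove it, we write the wave kernel as an integral over broken geodesics, as [Co] does for the heat kernel. We localize in frequency by a Gaussian window, as in [Sj], and push the contour along the gradient of the length, uniformly in the number of vertices. In nonpositive curvature, a long path which comes back must turn by a definite total angle. Its bending energy is then at least $c/s$, which is exactly what Nevanlinna's theorem requires.

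Section 2 fixes the notation and Section 3 contains the statements. They are proved in Section 4. The Appendix gives the convergence of Hadamard's series in the form that we use.

\section{Preliminaries}

For $\kappa,T>0$ we set, as in [Ha],
\[
\tilde S_\kappa=\{\tau:\dist(\tau,[0,\infty))<\kappa\},\qquad S_\kappa=\{\tau:|\im\tau^{1/2}|^2<\kappa\},
\]
and $\tilde D_T=\{t:\re(1/t)>1/T\}$. The set $S_\kappa$ is the interior of a parabola and contains $\tilde S_\kappa$.

A function $f$ analytic on $\tilde D_T$ satisfies $\mathcal P_{\kappa,T}$ if there are coefficients $f_0,f_1,\dots$ such that, for all $\kappa'<\kappa$ and $T'<T$,
\[
\Bigl|f(t)-\sum_{k<r}f_kt^k\Bigr|\leq K_{\kappa',T'}\,r!\,(|t|/\kappa')^r\qquad(r\geq0,\ t\in\tilde D_{T'}).
\]
If this holds for some $\kappa$ and $T$, we say that $\sum f_kt^k$ is \emph{Borel summable} with sum $f$, or simply that $f$ is Borel summable.

\begin{theorem}[Nevanlinna, see {[So]}]\label{nev}
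The function $f$ satisfies $\mathcal P_{\kappa,T}$ if and only if
\begin{equation}\label{laplace}
f(t)=\int_0^\infty\hat f(\tau)e^{-\tau/t}\frac{d\tau}t,
\end{equation}
where $\hat f$ is analytic on $\tilde S_\kappa$ and is $O(e^{|\tau|/T'})$ on $\tilde S_{\kappa'}$ for all $\kappa'<\kappa$, $T'<T$. In that case $\hat f(\tau)=\sum f_k\tau^k/k!$ near $0$.
\end{theorem}

Our Borel transforms will satisfy, for some $C$,
\begin{equation}\label{growth}
|\hat f(\tau)|\leq C\exp\bigl(C|\tau|^{1/2}\log(2+|\tau|)\bigr).
\end{equation}
Then $T$ is arbitrary and (\ref{laplace}) converges for $\re t>0$.

We write $\alpha!$ for Euler's function at $\alpha+1$. The distributions $Y_\alpha(\tau)=\tau_+^\alpha/\alpha!$ are defined for all real $\alpha$ by analytic continuation. One has $Y_\alpha*Y_{\alpha'}=Y_{\alpha+\alpha'+1}$, and the transform (\ref{laplace}) of $Y_\alpha$ is $t^\alpha$. We put $\beta=(\nu-1)/2$.

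Let $\Gamma=\pi_1(M)$, acting on $X$ and on the lifted bundle. For $\gamma\in\Gamma$, let $Z_\gamma$ be its centralizer, and let
\[
X_\gamma=Z_\gamma\backslash X,\qquad d_\gamma(x)=d(x,\gamma x),\qquad L_\gamma=\min d_\gamma,\qquad\Min\gamma=\{x\in X:d_\gamma(x)=L_\gamma\}.
\]
At most $Ce^{CR}$ elements of $\Gamma$ move some point of a fixed compact fundamental domain by $R$ or less. Hence $\{d_\gamma\leq R\}$ is compact in $X_\gamma$, with volume at most $Ce^{CR}$. The triangle inequality gives
\begin{equation}\label{triangle}
d(x,\gamma^nx)\leq nL_\gamma+2\dist(x,\Min\gamma)\qquad(n\geq1).
\end{equation}
If $M$ has no conjugate points, which is the case under (H1), then every geodesic of $X$ is minimizing and $d^2$ is analytic on $X\times X$. By (\ref{triangle}), all closed geodesics in the free homotopy class of $\gamma$ then have length $L_\gamma$.

We fix a complex neighbourhood of $M$ to which the metric, the bundle and $H$ extend, and we lift it to $X$. Complex neighbourhoods in $X\times X$ are always taken $\Gamma$-invariant.

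For $\re t>0$, the kernel $p_t$ has Gaussian decay [C-G-T]. Summing over $\Gamma$ and grouping the terms by conjugacy classes $[\gamma]$ gives the absolutely convergent series
\begin{equation}\label{orbital}
\sum_{n\geq1}e^{-\lambda_nt}=\sum_{[\gamma]}I_\gamma(t),\qquad I_\gamma(t)=\int_{X_\gamma}\tr\bigl(\gamma^{-1}p_t(\gamma x,x)\bigr)\,dx.
\end{equation}

\section{Main results}

The first theorem is about the kernel. The points $x$ and $y$ need not be close.

\begin{theorem}\label{kernel}
Assume (H1) or (H2), and let $x,y\in X$. There is $\kappa>0$ such that
\[
\hat v(\tau,x,y)=\sum_{k\geq0}a_k(x,y)\frac{\tau^k}{k!}
\]
extends analytically to $\tilde S_\kappa$ and satisfies (\ref{growth}) there. For $\re t>0$,
\begin{equation}\label{sum}
\pc_t(x,y)=\int_0^\infty\hat v(\tau,x,y)e^{-\tau/t}\frac{d\tau}t.
\end{equation}
In particular (\ref{MP}) is Borel summable, with sum $\pc_t(x,y)$. Under (H2), one can replace $\tilde S_\kappa$ by $S_\kappa$.
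\end{theorem}

\begin{remark}
In [Ha] the Borel transform is entire. This cannot be expected here: on the hyperbolic plane it has singularities at $((d+2\pi ik)^2-d^2)/4$ for integers $k\neq0$ [L-L-T].
\end{remark}

The second theorem is the Poisson formula. It makes no nondegeneracy assumption on the closed geodesics, so fractional powers and logarithms must be allowed. We call the class $[\gamma]$ \emph{clean of dimension $m$} if $Z_\gamma\backslash\Min\gamma$ is a submanifold of dimension $m$ and the Hessian of $d_\gamma^2$ is nondegenerate on its normal bundle. The trivial class is clean of dimension $\nu$.

\begin{theorem}\label{poisson}
Assume (H1) or (H2). For $\re t>0$,
\begin{equation}\label{poissonformula}
\sum_{n\geq1}e^{-\lambda_nt}=(4\pi t)^{-\nu/2}\sum_{[\gamma]}e^{-L_\gamma^2/4t}\int_0^\infty\hat w_\gamma(\tau)e^{-\tau/t}\frac{d\tau}t.
\end{equation}
The term of index $[\gamma]$ is $I_\gamma(t)$, and it has the following properties.
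\begin{itemize}
\item For some $\kappa>0$, the function $\hat w_\gamma$ is analytic on $\{\re\tau>0,\ |\im\tau|<\kappa\}$ and satisfies (\ref{growth}) there.
\item For some integers $p,J$, it is given near $0$ by a convergent series
\begin{equation}\label{puiseux}
\hat w_\gamma(\tau)=\sum_{k\geq0}\sum_{j=0}^Jc_{k,j}\,\tau^{k/p}(\log\tau)^j.
\end{equation}
This series is the termwise Borel transform of the small time expansion of $(4\pi t)^{\nu/2}e^{L_\gamma^2/4t}I_\gamma(t)$.
\item If $[\gamma]$ is clean of dimension $m$, then $I_\gamma(t)=(4\pi t)^{-m/2}e^{-L_\gamma^2/4t}u_\gamma(t)$, where $u_\gamma$ satisfies $\mathcal P_{\kappa,T}$ for some $\kappa>0$ and every $T$.
\end{itemize}
\end{theorem}

The constants may depend on $\gamma$. In negative curvature, each nontrivial class contains exactly one closed geodesic and is clean of dimension one. Hence:

\begin{corollary}
If $M$ has negative curvature, then (\ref{selberg}) holds, and each of the functions $u_1,u_\gamma$ is the Borel sum of its expansion in powers of $t$.
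\end{corollary}

\begin{remark}
These expansions are the classical ones [Co, Su]. For the Laplacian on functions, $u_\gamma(0)=L_\gamma^\sharp|\det(1-\Pi_\gamma)|^{-1/2}$, where $L_\gamma^\sharp$ is the primitive length and $\Pi_\gamma$ is the linearized Poincar\'e map. On a flat torus, (\ref{poissonformula}) is the formula of [Ha].
\end{remark}

The last theorem describes the role of conjugate points. It uses a weaker notion of summation, with no uniform strip.

\begin{theorem}\label{converse}
For any closed analytic $M$, the following are equivalent.
\begin{itemize}
\item[(i)] $M$ has no conjugate points.
\item[(ii)] For almost every $(x,y)\in X\times X$ and for small $t>0$, $\pc_t(x,y)$ is the transform (\ref{laplace}) of a real analytic function on $[0,\infty)$ of at most exponential growth.
\end{itemize}
If (i) holds, then for all $x,y$ the function $\hat v$ continues analytically along $[0,\infty)$, it is $O(e^{C\sqrt\tau})$ there, and (\ref{sum}) holds for $\re t>0$.
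\end{theorem}

\begin{corollary}\label{dichotomy}
Suppose that $M$ is a surface, or is diffeomorphic to a torus, or has a hyperbolic fundamental group. Then $\pc_t(x,y)$ is Borel summable for almost every $(x,y)$ if and only if $M$ has no conjugate points. On a torus, this happens only for flat metrics.
\end{corollary}

We do not know whether the uniform strip of Theorem \ref{kernel} exists for every $M$ without conjugate points. Assumptions (H1) and (H2) are used only in Lemma \ref{bending}.

\section{Proof of the theorems}

The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on the variables $N$, $s$, $h$, $\lambda$ introduced below.

\subsection{The wave kernel}

Let $E(s,x,y)$ be the kernel of $\sin(s\sqrt H)/\sqrt H$ on $X$, for $s>0$. It vanishes for $s<d(x,y)$. The following classical lemma is proved in the Appendix.

\begin{lemma}\label{hadamard}
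Let $R$ be smaller than the injectivity radius of $X$. There are $\kappa,\sigma>0$ such that the series $\hat v(\tau,x,y)$ converges to an analytic function for $|\tau|<\kappa$ and $(x,y)$ in a complex neighbourhood of $\{d\leq R\}$. Moreover, for $0<s<\min(R,d+\sigma)$,
\begin{equation}\label{had}
E(s,x,y)=\sqrt\pi\,(4\pi)^{-\nu/2}\sum_{k\geq0}a_k(x,y)\,Y_{k-\beta}\Bigl(\frac{s^2-d^2}4\Bigr).
\end{equation}
\end{lemma}

Multiplying the metric by a large constant, and dividing $H$ by it, only rescales $t$. We may therefore assume that the injectivity radius of $M$ exceeds $10$, that $\hat v$ converges for $|\tau|<100$ near $\{d\leq10\}$, and that (\ref{had}) holds for all $0<s<10$.

We treat the kernel and the trace together. A \emph{boundary condition} is either a pair $(x,y)$ or a class $[\gamma]$. We fix one. For an even function $m(\mu)$ we set, respectively,
\begin{align*}
\Lambda(m)&=m(\sqrt H)(x,y),&L&=d(x,y),\\
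\Lambda(m)&=\int_{X_\gamma}\tr\bigl(\gamma^{-1}m(\sqrt H)(\gamma x,x)\bigr)\,dx,&L&=L_\gamma.
\end{align*}
Let $W(s)=\Lambda(\cos s\mu)$. This is an even distribution in $s$ which vanishes for $|s|<L$.

Let $\varphi$ be a test function supported in $[-R,R]$. The operator $H$ is bounded below. By finite propagation speed and the Sobolev inequality, the kernel of $\int\varphi(s)\cos(s\sqrt H)\,ds$ is supported in $\{d\leq R\}$ and bounded by $Ce^{CR}\|\varphi\|_{C^k}$, for a fixed $k$; see [C-G-T]. Hence
\begin{equation}\label{order}
|\langle W,\varphi\rangle|\leq Ce^{CR}\|\varphi\|_{C^k}.
\end{equation}
Fix a large integer $a$. For $m$ even and analytic in the strip $|\im\mu|\leq a$, put
\[
\|m\|=\sup_{|\im\mu|\leq a}(1+|\mu|)^a|m(\mu)|.
\]
The Fourier transform of $m$ and its first $k$ derivatives are $O(\|m\|e^{-a|s|})$. By (\ref{order}) and a partition of unity,
\begin{equation}\label{trivial}
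|\Lambda(m)|\leq C\|m\|.
\end{equation}

\subsection{The bending energy}

Let $N\geq2$. A \emph{chain} is a sequence $z=(x_0,\dots,x_N)$ in $X$. For a pair we require $x_0=y$ and $x_N=x$, and the vertices $x_1,\dots,x_{N-1}$ are free. For a class we require $x_N=\gamma x_0$, the vertices $x_0,\dots,x_{N-1}$ are free, and chains are taken modulo $Z_\gamma$. In this case we also extend the chain by $x_{j+N}=\gamma x_j$. Let $\mathcal C_N$ be the manifold of chains, and put
\[
d_j=d(x_{j-1},x_j),\qquad\ell=d_1+\dots+d_N.
\]
The set where all $d_j\leq4$ is compact in $\mathcal C_N$ and has volume at most $C^N$.

When all $d_j$ lie in $(0,10)$, a chain is a broken geodesic. The gradient $\nabla_j\ell$ at a free vertex is the incoming unit velocity minus the outgoing one. We put $\theta_j=|\nabla_j\ell|\leq2$, so that $|\nabla\ell|^2=\sum\theta_j^2$. For $N\leq s\leq2N$, define
\begin{equation}\label{defb}
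b_N(s)=\min\Bigl(1,\ \inf_z\Bigl\{\sum_j(d_j-s/N)^2+\sum_j\theta_j^2\Bigr\}\Bigr),
\end{equation}
where $z$ runs over the chains with $|d_j-s/N|\leq1/8$ for all $j$. These chains satisfy $7N/8\leq\ell\leq3N$.

\begin{lemma}\label{bending}
Assume that $M$ has no conjugate points. Then $b_N$ has a positive lower bound on each compact subset of $[N,2N]\cap(L,\infty)$. Moreover, for large $N$ and all $s\in[N,2N]$:
\begin{itemize}
\item[(a)] $b_N(s)\geq e^{-CN}$ if the boundary condition is a pair;
\item[(b)] $b_N(s)\geq c/N$ under (H1);
\item[(c)] $b_N(s)\geq c$ under (H2).
\end{itemize}
\end{lemma}

\begin{proof}
If the expression in braces in (\ref{defb}) vanishes, the chain is a geodesic of length $s$ from $y$ to $x$, or a closed geodesic of length $s$ in the class $[\gamma]$. Then $s=L$. The first assertion follows by compactness.

Consider an arc of length $R$ of the broken geodesic. By Gronwall's lemma, it ends within $Ce^{CR}\max\theta_j$ of the end of the geodesic with the same length and initial velocity. That geodesic is minimizing, so the ends of the arc are at distance at least
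\begin{equation}\label{gronwall}
R-Ce^{CR}\max\theta_j.
\end{equation}
Taking $R=\ell$ proves (a).

Assume (H2), so that $X$ is a hyperbolic metric space. We use the local-to-global property of quasi-geodesics [C-D-P, Ch.~3, Th.~1.4]. It gives $R$ and $A$ with the following property: if every arc of length at most $R$ of a path exceeds the distance of its ends by at most $1$, then every arc has length at most $A$ times the distance of its ends, plus $A$. By (\ref{gronwall}), this applies as soon as $\max\theta_j$ is smaller than some $\theta_*>0$. For a pair it gives $\ell\leq AL+A$. For a class, we apply it to $n$ periods, use (\ref{triangle}) and let $n\to\infty$; this gives $\ell\leq AL$. Both are false for large $N$. Hence $\max\theta_j\geq\theta_*$, which proves (c).

Assume (H1), and put $\Theta=\sum\theta_j$. Follow the distance from $x_0$ along the broken geodesic. Its derivative is $1$ on the first segment, is nondecreasing on each segment by convexity, and drops by at most $\theta_j$ at the vertex $x_j$. For a pair we get $L\geq\ell(1-\Theta)$, so $\Theta\geq1/2$ for large $N$. For a class, the same argument over $n$ periods gives
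\begin{equation}\label{fenchel}
d(x_0,\gamma^nx_0)\geq n\ell(1-n\Theta).
\end{equation}
The set of points at distance $1$ from $\Min\gamma$ is compact modulo $Z_\gamma$, so $d_\gamma\geq L+c_\gamma$ on it for some $c_\gamma>0$. Since $d_\gamma$ is convex and $d_\gamma(x_0)\leq\ell$, it follows that $\dist(x_0,\Min\gamma)\leq1+\ell/c_\gamma$. Fix $n\geq8/c_\gamma$. By (\ref{triangle}) and (\ref{fenchel}),
\[
1-n\Theta\leq\frac L\ell+\frac2{n\ell}+\frac14\leq\frac12
\]
for large $N$. In both cases $\Theta\geq c$, and $\sum\theta_j^2\geq\Theta^2/N$ gives (b).
\end{proof}

\subsection{The deformation of the contour}

This subsection and the next one need no assumption on conjugate points.

We begin with a single step. Let $1\leq h\leq2$ and $\lambda\geq2$. Fix $\psi\in C_c^\infty((1/4,4))$ with $0\leq\psi\leq1$ and $\psi=1$ on $[1/2,3]$. Put
\[
\phi(u)=iu-\frac{u^2}2,\qquad w(s)=\Bigl(\frac\lambda{2\pi}\Bigr)^{1/2}e^{\lambda\phi(s-h)},\qquad m(\mu)=2\int\psi(s)w(s)\cos(s\mu)\,ds.
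\]
Note that
\begin{equation}\label{rephi}
\re\phi(u)=-\im u+\tfrac12(\im u)^2-\tfrac12(\re u)^2.
\end{equation}
Let $k(x,y)$ be the kernel of $m(\sqrt H)$. It vanishes for $d\geq4$.

\begin{lemma}\label{step}
At real points, $|k|\leq\lambda^C$, and $|k|\leq\lambda^Ce^{-\lambda/128}$ if $|d-h|\geq1/8$. Moreover $k$ extends analytically to a complex neighbourhood, of fixed width, of $\{|d-h|\leq1/4\}$. On this neighbourhood,
\begin{equation}\label{stepbound}
|k|\leq\lambda^C\bigl|e^{\lambda\phi(d-h)}\bigr|,
\end{equation}
where $d$ denotes the analytic extension of the distance.
\end{lemma}

\begin{proof}
We have $k=-2\int(\psi w)'E\,ds$. Put $\tau=(s^2-d^2)/4$. By (\ref{had}),
\[
E=\partial_\tau^\nu\bigl(\tau_+^{\nu-\beta}A(\tau,x,y)\bigr),
\]
where $A$ is analytic for $|\tau|<100$. Since $\partial_\tau=(2/s)\partial_s$, integrations by parts give
\[
k(x,y)=\int_d^4\tilde w(s)\,\tau^{\nu-\beta}A(\tau,x,y)\,ds.
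\]
Here $|\tilde w(s)|\leq\lambda^Ce^{-\lambda(s-h)^2/2}$ on the real line. On $[1/2,3]$, $\tilde w$ is the product of $\lambda^{1/2}e^{\lambda\phi(s-h)}$ and a fixed polynomial in $\lambda,h,s,1/s$. This proves the first bound, and the second one when $d\geq h+1/8$.

Let $s_*$ satisfy $|\re s_*-h|\leq1/3$ and $|\im s_*|\leq1/20$. By (\ref{rephi}), $\re\phi(s_*-h)>-1/8$. Join $s_*$ to $3$ by going up to $s_*+i/4$, then horizontally to the line $\re s=3$, then down to $3$. The function $\re\phi(s-h)$ decreases on the first segment, and is at most $-1/8$ on the other two. So it is at most $\re\phi(s_*-h)$ on the whole path.

If $d\leq h-1/8$, we move the part $[h-1/8,3]$ of the integral onto this path, with $s_*=h-1/8$. This completes the second bound. If $(x,y)$ is complex and close to $\{|d-h|\leq1/4\}$, the integral from $d$ to $3$ is analytic in $(x,y)$, and we move it onto the path with $s_*=d$. The integral over $[3,4]$ is analytic too, and is $O(\lambda^Ce^{-\lambda/2})$. This proves (\ref{stepbound}).
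\end{proof}

Now let $N\geq2$ and put
\[
g_\lambda(\mu)=e^{-N(\mu-\lambda)^2/2\lambda},\qquad G_{\lambda,s}(\mu)=e^{-is\mu}g_\lambda(\mu)+e^{is\mu}g_\lambda(-\mu).
\]

\begin{proposition}\label{chain}
For $N\leq s\leq2N$ and $\lambda\geq N$,
\begin{equation}\label{chainbound}
|\Lambda(G_{\lambda,\pm s})|\leq\lambda^{CN}e^{-c\lambda b_N(s)}.
\end{equation}
\end{proposition}

\begin{proof}
We treat the sign $+$. For the other sign, replace $i$ by $-i$ throughout. Take $h=s/N$.

We first compare $G_{\lambda,s}$ with $m^N$. Let
\[
f(\mu)=\int w(s')e^{-is'\mu}\,ds'=e^{-ih\mu-(\mu-\lambda)^2/2\lambda}.
\]
Then $G_{\lambda,s}=f(\mu)^N+f(-\mu)^N$ and $m=f(\mu)+f(-\mu)+r(\mu)$. The remainder $r$ comes from $(1-\psi)w$, which is supported in $|s'-h|\geq1/2$. Integrating by parts, we get $\|r\|\leq\lambda^Ce^{-\lambda/8}$. Also $f(\mu)f(-\mu)=e^{-\lambda-\mu^2/\lambda}$ has norm at most $\lambda^Ce^{-\lambda}$. Finally $f$ and $r$ are bounded by $C$ in the strip $|\im\mu|\leq a$. Expanding the $N$-th power gives
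\[
\|m^N-G_{\lambda,s}\|\leq C^N\lambda^Ce^{-\lambda/8}.
\]
By (\ref{trivial}), and since $b_N\leq1$, it suffices to prove (\ref{chainbound}) for
\begin{equation}\label{pathint}
\Lambda(m^N)=\int_{\mathcal C_N}k(x_N,x_{N-1})\cdots k(x_1,x_0)\,dz.
\end{equation}
For a class, the integrand is understood to be multiplied by $\gamma^{-1}$ and traced.

Let $\mathcal U\subset\mathcal C_N$ be the open set where $|d_j-h|<1/4$ for all $j$. By Lemma \ref{step}, the complement of $\mathcal U$ contributes at most $\lambda^{CN}e^{-\lambda/128}$.

Fix a smooth function $\chi_1$ with values in $[0,1]$, equal to $1$ on $[-1/8,1/8]$ and supported in $[-1/5,1/5]$. Let $\chi(z)=\prod_j\chi_1(d_j-h)$. This function has compact support in $\mathcal U$. For a small $\varepsilon>0$, we move each free vertex to the complex point
\[
\tilde x_j=\exp_{x_j}(iv_j),\qquad v_j=\varepsilon\chi(z)\nabla_j\ell.
\]
For a pair we put $v_0=v_N=0$, and for a class we let $v_N$ be the image of $v_0$ by $\gamma$. Since $|v_j|\leq2\varepsilon$, each pair $(\tilde x_j,\tilde x_{j-1})$ lies in the neighbourhood of Lemma \ref{step} as soon as $\varepsilon$ is small, independently of $N$. The integrand in (\ref{pathint}), including the volume element, is holomorphic there. By Stokes' formula, applied to the homotopy obtained by varying $\varepsilon$, the integral over $\mathcal U$ is unchanged. In normal coordinates at the vertices, the Jacobian matrix of $z\mapsto\tilde z$ has size at most $\nu N$ and entries bounded by $C$. Its determinant is therefore at most $(CN)^{\nu N}\leq\lambda^{CN}$.

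Let $\tilde d_j=d(\tilde x_{j-1},\tilde x_j)$. Each $d_j$ depends on two vertices only, and is uniformly analytic near $\mathcal U$. Taylor's formula gives
\[
\tilde d_j=d_j+i\langle\nabla d_j,v\rangle+O(|v_{j-1}|^2+|v_j|^2).
\]
Summing over $j$, we obtain, with constants independent of $N$,
\[
\sum_j\im\tilde d_j\geq(\varepsilon-C\varepsilon^2)\chi|\nabla\ell|^2,\qquad\sum_j|\tilde d_j-d_j|^2\leq C\varepsilon^2\chi|\nabla\ell|^2.
\]
Moreover $(\re\tilde d_j-h)^2\geq\frac12(d_j-h)^2-|\tilde d_j-d_j|^2$. By (\ref{rephi}), for a fixed small $\varepsilon$,
\[
\sum_j\re\phi(\tilde d_j-h)\leq-\frac\varepsilon2\chi|\nabla\ell|^2-\frac14\sum_j(d_j-h)^2.
\]
If all $|d_j-h|\leq1/8$, then $\chi=1$ and the right side is at most $-cb_N(s)$. Otherwise it is at most $-1/256$. By (\ref{stepbound}), the deformed integrand is at most $\lambda^{CN}e^{-c\lambda b_N(s)}$. Since $\mathcal U$ has volume at most $C^N$, the proof is complete.
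\end{proof}

\subsection{The radius of analyticity}

\begin{proposition}\label{radius}
Let $s_0\geq3$, $N=\lfloor s_0-1/2\rfloor$, $0<\varrho\leq1/2$ and $0<b\leq1$. Assume that $b_N\geq b$ on $[s_0-\varrho,s_0+\varrho]$. Then $W$ extends analytically to the disc $|s-s_0|<c\varrho b$, and
\[
|W(s)|\leq(N/b)^{CN}\ \text{ on this disc},\qquad|W(s_0)|\leq C^Nb^{-C}.
\]
The constants do not depend on $s_0$, $\varrho$, $b$.
\end{proposition}

\begin{proof}
Note that $N\geq2$ and $[s_0-\varrho,s_0+\varrho]\subset[N,2N]$. Put $\lambda_0=K(N/b)\log(N/b)$, where $K$ is a large constant, and
\[
\omega(\mu)=1-\Bigl(\frac N{2\pi}\Bigr)^{1/2}\int_{\lambda_0}^\infty\bigl(g_\lambda(\mu)+g_\lambda(-\mu)\bigr)\frac{d\lambda}{\sqrt\lambda}.
\]
The function $\omega$ is even and entire. As distributions in $s$,
\begin{equation}\label{split}
W(s)=\Lambda(\omega\cos s\mu)+\frac12\Bigl(\frac N{2\pi}\Bigr)^{1/2}\int_{\lambda_0}^\infty\Lambda(G_{\lambda,s}+G_{\lambda,-s})\frac{d\lambda}{\sqrt\lambda}.
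\end{equation}
Indeed, after integration against a test function in $s$, the corresponding identity between functions of $\mu$ converges for the norm $\|\cdot\|$.

\emph{The first term.} For real $\mu$ one has the classical integral
\begin{equation}\label{classical}
\Bigl(\frac N{2\pi}\Bigr)^{1/2}\int_0^\infty g_\lambda(\mu)\frac{d\lambda}{\sqrt\lambda}=e^{N(\mu-|\mu|)}.
\end{equation}
In the strip $|\im\mu|\leq a$ we have $|g_\lambda(\mu)|\leq e^{Na^2/2}g_\lambda(\re\mu)$ for $\lambda\geq1$, hence $|\omega|\leq C^N$. Suppose in addition that $\re\mu\geq4\lambda_0$, where we may assume $\lambda_0\geq a$. Analytic continuation of (\ref{classical}) gives
\[
\omega(\mu)=-e^{-2N\mu}+\Bigl(\frac N{2\pi}\Bigr)^{1/2}\int_0^{\lambda_0}\bigl(g_\lambda(\mu)+g_\lambda(-\mu)\bigr)\frac{d\lambda}{\sqrt\lambda}.
\]
In this integral $\re(\mu\pm\lambda)^2\geq(\re\mu)^2/2$. Therefore $|\omega(\mu)|\leq C(N\lambda_0)^{1/2}e^{-N\re\mu}$. We also have $|\cos s\mu|\leq e^{a|s|+|\im s||\re\mu|}$. By (\ref{trivial}), the first term of (\ref{split}) is analytic for $|s-s_0|<1/2$, and
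\begin{equation}\label{low}
|\Lambda(\omega\cos s\mu)|\leq C^N\lambda_0^C\,e^{4\lambda_0|\im s|}.
\end{equation}

\emph{The second term.} Let $\lambda\geq\lambda_0$, with $K$ large enough. The functions $s\mapsto\Lambda(G_{\lambda,\pm s})$ are entire. On the disc $|s-s_0|\leq\varrho$, they are bounded by $C^N\lambda^Ce^\lambda\leq e^{2\lambda}$, by (\ref{trivial}). On its real diameter, they are bounded by $e^{-c_1\lambda b}$ for some $c_1>0$, by Proposition \ref{chain} and the choice of $\lambda_0$.

We apply the two constants theorem in each half disc. Seen from a point $s$ with $|s-s_0|\leq\varrho/2$, the half circle has harmonic measure at most $C|\im s|/\varrho$. Hence
\[
|\Lambda(G_{\lambda,\pm s})|\leq e^{-c_1\lambda b/2}\qquad\text{for }|s-s_0|<c\varrho b.
\]
The second term of (\ref{split}) is thus analytic on this disc and bounded by $C\sqrt N/b$. Since $\lambda_0|\im s|\leq KN\log(N/b)$ there, (\ref{low}) gives both estimates.
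\end{proof}

We now pass to the Borel plane. Let $\mathcal W$ be the push-forward of $W$ by the map $s\mapsto\tau=(s^2-L^2)/4$. It is a distribution supported in $[0,\infty)$, equal to $4W(s)/s$ for $\tau>0$, where $s=(L^2+4\tau)^{1/2}$. For $\alpha\geq0$, put
\[
F_\alpha=(4\pi)^\alpha\,Y_\alpha*\mathcal W.
\]
Recall that $e^{-t\mu^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}\cos(s\mu)\,ds$. With (\ref{order}), this gives, for $\re t>0$ and in the sense of distributions,
\begin{equation}\label{transmute}
\int F_\alpha(\tau)e^{-\tau/t}\frac{d\tau}t=(4\pi t)^{\alpha+1/2}e^{L^2/4t}\,\Lambda(e^{-t\mu^2}).
\end{equation}

\begin{lemma}\label{global}
Assume that $M$ has no conjugate points. Then $F_\alpha$ is analytic on $(0,\infty)$. For a pair, it is $O(e^{C\sqrt\tau})$ as $\tau\to+\infty$.

Let $\tau_1>0$. Under (H1), $F_\alpha$ extends analytically to $\{\re\tau>\tau_1,\ |\im\tau|<\kappa\}$ for some $\kappa>0$, with the bound (\ref{growth}). Under (H2), the same holds on $\{\re\tau>\tau_1,\ |\im\tau|<\kappa(\re\tau)^{1/2}\}$.
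\end{lemma}

\begin{proof}
The distribution $W$ is analytic on $(L,\infty)$. For $s\geq3$ this follows from Lemma \ref{bending} and Proposition \ref{radius}. For $s<3$ it follows from (\ref{had}), since $L_\gamma>10$ when $\gamma\neq1$.

For large $s_0$, we use Proposition \ref{radius} with $\varrho=1/2$ and with the bounds (a), (b), (c) of Lemma \ref{bending}. In case (a), $|W(s_0)|\leq e^{Cs_0}$. In cases (b) and (c), $W$ is analytic and bounded by $s_0^{Cs_0}$ on a disc centred at $s_0$, of radius $c/s_0$ and $c$ respectively. Since $d\tau/ds=s/2$, the corresponding radii in the variable $\tau$ are $c$ and $c\sqrt\tau$. These discs are centred on the real axis, so the extensions agree on their intersections. This proves all the assertions for $\mathcal W$ in place of $F_\alpha$, and for every $\tau_1>0$.

Let $\tau_2=\tau_1/2$, and write $\mathcal W=\mathcal W_0+1_{\{\tau>\tau_2\}}\mathcal W$, where $\mathcal W_0$ is supported in $[0,\tau_2]$. For $\tau>\tau_2$,
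\[
\alpha!\,(4\pi)^{-\alpha}F_\alpha(\tau)=\langle\mathcal W_0,(\tau-\cdot)^\alpha\rangle+\int_{\tau_2}^\tau(\tau-\tau')^\alpha\,\mathcal W(\tau')\,d\tau'.
\]
The first term is analytic for $\re\tau>\tau_1$ and has polynomial growth. The second one extends, by integration along a segment, to any convex domain which contains $\tau_2$ and on which $\mathcal W$ is analytic. The domains in the statement are convex, so the assertions pass to $F_\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}}

Assume only that $M$ has no conjugate points, so that Lemma \ref{hadamard} holds for every $R$. Take the boundary condition $(x,y)$. If $x\neq y$, then $W=\partial_sE$ for $s>0$, so $\mathcal W=2\partial_\tau E$. By (\ref{had}), near $\tau=0$,
\begin{equation}\label{local}
F_\beta=\sum_{k\geq0}a_k(x,y)\,Y_{\beta-1}*Y_{k-\beta}=\sum_{k\geq0}a_k(x,y)\,Y_k.
\end{equation}
This holds on an interval independent of $(x,y)$ as long as $d(x,y)$ is bounded. Both sides depend continuously on $(x,y)$ as distributions, so it also holds for $x=y$.

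Thus $F_\beta$ vanishes for $\tau<0$ and equals $\hat v$ for small $\tau>0$. By Lemma \ref{global}, it continues $\hat v$ analytically along $[0,\infty)$, with growth $O(e^{C\sqrt\tau})$. Formula (\ref{transmute}) with $\alpha=\beta$ is then (\ref{sum}). This proves the last assertion of Theorem \ref{converse}, and hence the implication (i)$\Rightarrow$(ii).

Now assume (H1) or (H2). Let $\hat v$ converge for $|\tau|<3\tau_1$. The union of the disc $|\tau|<2\tau_1$ and the domain of Lemma \ref{global} contains $\tilde S_\kappa$ for small $\kappa$. Under (H2), it contains $S_\kappa$ for small $\kappa$. The bound (\ref{growth}) holds there, and Theorem \ref{nev} concludes the proof.\qed

\subsection{Proof of Theorem \ref{poisson}}

Take the boundary condition $[\gamma]$ and put $\hat w_\gamma=F_\beta$. Let $q=(d_\gamma^2-L_\gamma^2)/4$. This is a nonnegative, proper, analytic function on $X_\gamma$. The operations which lead from $W$ to $F_\beta$ commute with integration over $X_\gamma$. By (\ref{local}), near $\tau=0$,
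\begin{equation}\label{fibre}
\hat w_\gamma(\tau)=\int_{\{q<\tau\}}\tr\bigl(\gamma^{-1}\hat v(\tau-q(x),\gamma x,x)\bigr)\,dx.
\end{equation}
In particular $\hat w_\gamma$ is a bounded function near $0$. Then (\ref{orbital}), (\ref{transmute}) and Lemma \ref{global} give (\ref{poissonformula}).

We use the following theorem of Cluckers and Miller [C-M]; see also [C-L-R]. If a globally subanalytic function is integrable with respect to some of its variables, its integral is a finite sum of products of globally subanalytic functions and of logarithms of positive such functions.

The integrand in (\ref{fibre}) is analytic near the compact set $\{q(x)\leq\tau\leq\tau_0\}$, for small $\tau_0$. We cut this set into finitely many semianalytic pieces contained in charts, and apply the theorem to real and imaginary parts. A globally subanalytic function of one variable has a convergent Puiseux expansion at $0^+$. Its logarithm, when defined, is a multiple of $\log\tau$ plus such an expansion. We obtain (\ref{puiseux}); negative powers, and logarithms with $k=0$, are absent because $\hat w_\gamma$ is bounded.

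The series (\ref{puiseux}) defines a bounded analytic function on a half disc $\{\re\tau>0,\ |\tau|<2\tau_1\}$. Together with Lemma \ref{global}, this proves the first property. By Watson's lemma, the small time expansion of the Laplace integral is obtained from (\ref{puiseux}) by the substitution
\[
\tau^\alpha(\log\tau)^j\longmapsto\partial_\alpha^j(\alpha!\,t^\alpha).
\]
This substitution is triangular in $j$ and invertible, and its inverse is the termwise Borel transform. This proves the second property.

Finally, let $[\gamma]$ be clean of dimension $m$. Then $m\geq1$, since $\Min\gamma$ contains a geodesic. We claim that
\begin{equation}\label{clean}
\hat w_\gamma(\tau)=\tau^{(\nu-m)/2}\times(\text{a convergent power series in }\tau).
\end{equation}
If $m=\nu$, then $q=0$ and this is clear. Otherwise, for a unit vector $e$ normal to $\{q=0\}$, we have $q(\exp re)=r^2(c_e+O(r))$ with $c_e>0$. So $\xi=r(c_e+O(r))^{1/2}$ is an analytic coordinate on the normal geodesic, and $q=\xi^2$. In polar coordinates, (\ref{fibre}) becomes
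\[
\hat w_\gamma(\tau)=\int_0^{\sqrt\tau}\xi^{\nu-m-1}B(\tau,\xi)\,d\xi.
\]
Here $B$ is an integral over the compact unit normal bundle and is analytic near $(0,0)$. The symmetry $e\mapsto-e$ shows that $B$ is even in $\xi$. This proves (\ref{clean}).

Put $\hat u_\gamma=F_{(m-1)/2}$. It is a constant multiple of $Y_{(m-\nu)/2-1}*\hat w_\gamma$, and this convolution sends $Y_{k+(\nu-m)/2}$ to $Y_k$. By (\ref{clean}), $\hat u_\gamma$ is given for small $\tau>0$ by a convergent power series, and has no singular part at $0$. By Lemma \ref{global}, it extends to some $\tilde S_\kappa$ with the bound (\ref{growth}). By (\ref{transmute}), its transform (\ref{laplace}) is $u_\gamma$. Theorem \ref{nev} gives the third property.\qed

\subsection{Proof of Theorem \ref{converse} and Corollary \ref{dichotomy}}

It remains to prove (ii)$\Rightarrow$(i). Let $(x,y)$ be a pair with the property in (ii). Formula (\ref{transmute}) holds without any geometric assumption. By uniqueness of the Laplace transform, $F_\beta$ is smooth on $(0,\infty)$. So is $\mathcal W=(4\pi)^{-\beta}Y_{-\beta-2}*F_\beta$. Hence $W$ is smooth for $s>d(x,y)$.

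Suppose that $M$ has conjugate points. A geodesic does not minimize beyond a conjugate point, so the open set of vectors $\xi\in T_yX$ with $|\xi|>d(y,\exp_y\xi)$ is nonempty for all $y$ in some open set. Fix such a $y$. The regular points of the analytic map $\exp_y$ are dense. Therefore there is a nonempty open set of points $x$ which are joined to $y$ by a nonminimizing geodesic, of length less than some $R$.

By Sard's theorem, almost every such $x$ is a regular value of $\exp_y$. Near a regular value, the geodesics from $y$ of length at most $R$ belong to finitely many smooth families, with lengths $\ell_i(x)$. Where two of these lengths coincide, their gradients differ, because the two geodesics are distinct. So the lengths are pairwise distinct for almost every $x$.

For such an $x$, let $\ell_i(x)>d(x,y)$. We use the standard description of $\cos(s\sqrt H)$ as a sum of two elliptic Fourier integral operators, associated with the geodesic flow in the two time directions [D-G, \S1]. Near $(\ell_i(x),x)$ only one geodesic contributes, and its ends are not conjugate. The kernel is therefore conormal to the hypersurface $s=\ell_i(x)$, with a nonzero principal symbol. The two operators give opposite signs of the frequency dual to $s$, so they do not cancel. Hence $W$ is singular at $s=\ell_i(x)$. By Fubini's theorem, this contradicts (ii).

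We turn to Corollary \ref{dichotomy}. Borel summability implies (ii) by Theorem \ref{nev}, hence the absence of conjugate points. Conversely, let $M$ have no conjugate points. If $M$ is a torus, it is flat [B-I]. If $M$ is a surface, then $X$ is not compact, so the Euler characteristic is at most $0$. If it is $0$, the metric is flat [Ho], and if it is negative, $\pi_1(M)$ is hyperbolic. In every case (H1) or (H2) holds, and Theorem \ref{kernel} applies.\qed

\section{Appendix}

We prove Lemma \ref{hadamard}. The argument is Hadamard's [Had]; compare [L-L-T].

Let $y$ vary near a fixed point $y_0$, and choose orthonormal frames of the tangent space and of the bundle at $y$ which depend analytically on $y$. Write $x=\exp_y\xi$, and trivialize the bundle by parallel transport along the rays. Let $J(\xi,y)$ be the volume density in these coordinates, and let $Q=J^{1/2}HJ^{-1/2}$. The functions $f_k=J^{1/2}a_k$ are given by the transport equations
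\[
f_0=1,\qquad f_k(\xi,y)=-\int_0^1\theta^{k-1}(Qf_{k-1})(\theta\xi,y)\,d\theta.
\]
The coefficients of $Q$ extend to bounded analytic functions on $D\times U$. Here $U$ is a complex neighbourhood of $y_0$, and $D\subset\C^\nu$ is a bounded convex open neighbourhood of the real ball $|\xi|\leq R$.

Let $\delta(\xi)$ be $1$ minus the gauge of $D$. This function is Lipschitz and positive on $D$, and $\delta(\theta\xi)\geq\delta(\xi)$ for $0\leq\theta\leq1$. Cauchy's inequalities on polydiscs of radius $c\delta/(l+1)$ show that
\[
|f|\leq A\delta^{-l}\quad\Longrightarrow\quad|Qf|\leq CA(l+1)^2\delta^{-l-2}.
\]
The integral in $\theta$ gains a factor $1/k$. By induction, $|f_k|\leq C^kk!\,\delta^{-2k}$. Since $M$ is compact, finitely many points $y_0$ suffice. Thus $|a_k|\leq C^{k+1}k!$ on a complex neighbourhood of $\{d\leq R\}$, which proves the first assertion.

Let $E_k$ be the Riesz distribution $\sqrt\pi(4\pi)^{-\nu/2}Y_{k-\beta}((s^2-d^2)/4)$, supported in the forward cone $s\geq d$. For $s<R$, the transport equations give Hadamard's identity
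\[
(\partial_s^2+H)\sum_{k\leq K}a_kE_k=\delta_{s=0}\,\delta_{x=y}+(Ha_K)E_K;
\]
see [H\"o, \S17.4], and [B-G-P, Ch.~2] for bundles. Let $\Omega=\{s<\min(R,d+\sigma)\}$. On the part of $\Omega$ inside the cone, $0\leq(s^2-d^2)/4\leq\sigma R/2$. For small $\sigma$, the bound on $a_k$ shows that the series converges on $\Omega$ in the sense of distributions, and that $(Ha_K)E_K\to0$ there.

The difference between the sum of the series and $E$, extended by $0$ for $s<0$, therefore solves the homogeneous wave equation on $\Omega$ and vanishes for $s<0$. The set $\Omega$ contains the backward cone of each of its points. By finite propagation speed the difference is zero, which is (\ref{had}).\qed

\bigskip
\noindent REFERENCES
\medskip

{\parindent0pt\parskip4pt

[B-B] R. Balian, C. Bloch, Solution of the Schr\"odinger equation in terms of classical paths, Ann. Phys. \textbf{85} (1974), 514--545.

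[B-G-K] M. van den Berg, P. Gilkey, K. Kirsten, Growth of heat trace and heat content asymptotic coefficients, J. Funct. Anal. \textbf{261} (2011), 2293--2322.

[B-G-P] C. B\"ar, N. Ginoux, F. Pf\"affle, Wave equations on Lorentzian manifolds and quantization, European Mathematical Society (2007).

[B-I] D. Burago, S. Ivanov, Riemannian tori without conjugate points are flat, Geom. Funct. Anal. \textbf{4} (1994), 259--269.

[Be] P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, Math. Z. \textbf{155} (1977), 249--276.

[C-D-P] M. Coornaert, T. Delzant, A. Papadopoulos, G\'eom\'etrie et th\'eorie des groupes, Lecture Notes in Mathematics \textbf{1441} (1990).

[C-G-T] J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. \textbf{17} (1982), 15--53.

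[C-L-R] G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. \textbf{44} (2000), 884--888.

[C-M] R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, Duke Math. J. \textbf{156} (2011), 311--348.

[C-V] P. Cartier, A. Voros, Une nouvelle interpr\'etation de la formule des traces de Selberg, The Grothendieck Festschrift II, Birkh\"auser (1990).

[Co] Y. Colin de Verdi\`ere, Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques I, II, Compositio Math. \textbf{27} (1973), 83--106, 159--184.

[D-G] J. J. Duistermaat, V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, Invent. Math. \textbf{29} (1975), 39--79.

[Do] H. Donnelly, On the wave equation asymptotics of a compact negatively curved manifold, Invent. Math. \textbf{45} (1978), 115--137.

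[Du] G. V. Dunne, Borel summation and analytic continuation of the heat kernel on hyperbolic space, arXiv:2109.03897.

[E-R-T] G. Eskin, J. Ralston, E. Trubowitz, On isospectral periodic potentials in $\R^n$, Comm. Pure Appl. Math. \textbf{37} (1984), 647--676.

[Ha] T. Harg\'e, Borel summation of the small time expansion of the heat kernel. The scalar potential case, arXiv preprint (January 2013).

[Had] J. Hadamard, Lectures on Cauchy's problem in linear partial differential equations, Yale University Press (1923).

[Ho] E. Hopf, Closed surfaces without conjugate points, Proc. Nat. Acad. Sci. USA \textbf{34} (1948), 47--51.

[H\"o] L. H\"ormander, The analysis of linear partial differential operators III, Springer (1985).

[Kl] W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov type, Ann. of Math. \textbf{99} (1974), 1--13.

[L-L-T] S. Li, Y. Li, X. Tang, Heat kernel and resurgence, arXiv:2606.21909.

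[Ru] R. O. Ruggiero, Expansive dynamics and hyperbolic geometry, Bol. Soc. Brasil. Mat. \textbf{25} (1994), 139--172.

[Sj] J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque \textbf{95} (1982).

[So] A. D. Sokal, An improvement of Watson's theorem on Borel summability, J. Math. Phys. \textbf{21} (1980), 261--263.

[Su] T. Sunada, Trace formula and heat equation asymptotics for a nonpositively curved manifold, Amer. J. Math. \textbf{104} (1982), 795--812.

}

\end{document}
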